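# Curvature and topology of level sets at the critical Sobolev regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polterovich and Sodin bounded the integrated number of components of the level sets of a function on a surface by its $W^{2,2}$ norm. We prove that, in every dimension $n\ge2$, the integrated total Betti number of the level sets is bounded by the $W^{n,1}$ norm. The order $n$ is optimal. The proof rests on an $L^1$ inequality for the total absolute curvature of level sets. We also settle the weighted barcode conjecture of I. Polterovich, L. Polterovich and Stojisavljević: it is true in dimension three and false on every manifold of dimension at least four.

## 1. Introduction

Let $M$ be a compact connected Riemannian manifold of dimension $n\ge2$, possibly with boundary. Write $b(X)$ for the sum of the Betti numbers of $X$ over a fixed field, and $b_0(X)$ for the number of components. For a function $f$, put $\Sigma_c=f^{-1}(c)$. For a nodal domain $\Omega$, that is, a component of $\{f\neq0\}$, put $m_\Omega=\max_\Omega|f|$. Let $\ell(f)$ be the sum of the lengths of the finite bars, in all degrees, in the sublevel persistence barcode of $f$.

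### Previous results

For $n=2$ and $f$ vanishing on $\partial M$, Polterovich and Sodin [PS, Theorem 1.5] proved
$$\int u(c)\,b_0(\Sigma_c)\,dc\le C\|u\circ f\|_2\,(\|f\|_2+\|\Delta f\|_2).\tag{1}$$
They deduced sharp bounds for $\sum m_\Omega$ and $\sum m_\Omega^2$. For Euclidean plane domains and $u=1$, they also obtained a bound by $\|D^2f\|_1$. Poliquin [Po] extended the bounds on nodal extrema to all dimensions for single eigenfunctions.

Under *uniform* bounds on derivatives, the integrability of $b_0(\Sigma_c)$ is a classical subject [Kr, Iv, Gu]. Yomdin [Y2] treated all Betti numbers. For $f\in W^{n,1}(\mathbb R^n)$, Bourgain, Korobkov and Kristensen [BKK] proved the qualitative statement that almost every level set is a finite union of compact $C^1$ hypersurfaces.

The strongest Sobolev estimate I know in general dimension is due to Buhovsky, Payette, I. Polterovich, L. Polterovich, Shelukhin and Stojisavljević [B+]. For $kp>n$, the number of finite bars longer than $\delta$ is at most
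$$C\delta^{-n/k}\|f\|_{W^{k,p}}^{n/k}.\tag{2}$$
Their theorem covers norms of sections of vector bundles; see [SS] for sub-Riemannian versions. Integrating (2) in $\delta$ bounds $\ell(f)$ when $k>n$. At $k=n$ the integral diverges, even for $p=\infty$, and $p=1$ is excluded altogether.

Finally, let $E_\lambda$ be the span of the Laplace eigenfunctions with eigenvalue at most $\lambda$, with Dirichlet conditions if $\partial M\ne\emptyset$. For $f\in E_\lambda$ and continuous $u\ge0$, put
$$\Phi_u(f)=\int_{\min f}^{\max f}u+\sum_{\text{finite bars }I}\int_Iu .$$
When $\partial M\ne\emptyset$, the upper limit $\max f$ is replaced by $0$. Conjecture 1.4.8 of [PPS] is the case $q=2$ of
$$\Phi_u(f)\le C(1+\lambda)^{n/2}\|u\circ f\|_q\qquad(f\in E_\lambda,\ \|f\|_2=1),\tag{3}$$
with $C$ independent of $\lambda,f,u$. It was proved for orientable surfaces in [PPS]. The unweighted case on closed manifolds of dimension $n\geq3$ was treated in [B+].

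### New results

Let $K$ be the Gauss–Kronecker curvature of a level set, defined where $\nabla f\ne0$.

**Theorem A.** For $n\ge2$ and $f\in C^n_c(\mathbb R^n)$,
$$\int_{\mathbb R}\int_{\Sigma_c\cap\{\nabla f\ne0\}}|K|\,d\mathcal H^{n-1}\,dc\le C_n\int_{\mathbb R^n}|D^nf|.$$

**Theorem B.** For every $f\in C^\infty(M)$, with no boundary condition,
$$\int_{\mathbb R}b(\Sigma_c)\,dc\le C_M\|f\|_{W^{n,1}}.\tag{4}$$
More generally, for $1\le p<\infty$,
$$\int_{\mathbb R}|c|^{p-1}b(\Sigma_c)\,dc+\sum_\Omega m_\Omega^p\le C_{M,p}\|f\|_p^{p-1}\|f\|_{W^{n,p}}.\tag{5}$$
Moreover, $\ell(f)\le C_M\|f\|_{W^{n,1}}$ for every $f\in W^{n,1}(M)$.

For functions at the critical order $k=n$, this improves (2) in two ways. The bar lengths are summable rather than in weak $\ell^1$, and the endpoint $p=1$ is reached.

Theorem B also extends [PS, Theorem 1.3] to every dimension: if $\|f\|_2=1$ and $\|f\|_{W^{n,2}}\le\lambda^{n/2}$, then $\sum m_\Omega+\sum m_\Omega^2\le C\lambda^{n/2}$.

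**Theorem C.** Let $n\ge3$ and $2\le q<\infty$. Then (3) holds on $M$ if and only if $q>n/2$. In particular, Conjecture 1.4.8 of [PPS] is true for $n=3$ and false on every $M$ with $n\ge4$.

Section 5 shows that (4) fails with fewer than $n$ derivatives. It also shows that for $n\ge3$ the natural analogue of (1),
$$\int u(c)\,b_0(\Sigma_c)\,dc\le C\|u\circ f\|_{p'}\|f\|_{W^{n,p}},\qquad \tfrac1p+\tfrac1{p'}=1,\tag{6}$$
fails for every $p>1$. Thus the only true case of (6) is the endpoint supplied by (4).

As in [PS] and Chern–Lashof [CL], we control topology by the Gauss map. The comparison with polynomials is in the spirit of Yomdin. The new step is a pointwise estimate. We move the centre $x$ of a Taylor polynomial along a ray from $z$, as in Sobolev's integral representation, and charge the curvature at $z$ to $|D^nf(x)|$. Semialgebraic geometry then bounds the total charge received by each $x$.

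## 2. Proof of Theorem A

Matrices and multilinear forms carry their operator norms. Constants in this section depend only on $n$. For a vector $G\ne0$ and a symmetric matrix $A$, set
$$w(G,A)=|G|^{-n}\,|\langle(\operatorname{adj}A)G,G\rangle|,$$
where $\operatorname{adj}$ denotes the adjugate. Put $w(0,A)=0$. Then $w(\nabla f,D^2f)=|K||\nabla f|$. By the coarea formula, Theorem A states that
$$\int w(\nabla f,D^2f)\le C\int|D^nf|.\tag{7}$$
For $n=2$ this follows from $w\le|A|$. Assume from now on that $n\ge3$.

### 2.1. Linear algebra

Put
$$\nu=G/|G|,\qquad B=|G|^{-1}(\mathrm{Id}-\nu\nu^T)A.$$
If $G$ and $A$ are the gradient and Hessian of a function, then $B=D\nu$. Let $s_1\ge\dots\ge s_n=0$ be the singular values of $B$, and put $J_j=s_1\cdots s_j=|\Lambda^jB|$.

Choose an orthonormal basis with last vector $\nu$. The first $n-1$ rows of $B$ are those of $A/|G|$, and its last row vanishes. Cauchy–Binet gives $|(\operatorname{adj}A)G|=|G|^nJ_{n-1}$. Hence
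$$w\le|G|J_{n-1}\le|G|s_{n-2}J_{n-2}\le|A|J_{n-2}.\tag{8}$$
Where $w>0$, we also have
$$|dw|\le C\big(J_{n-1}|dG|+J_{n-2}|dA|\big).\tag{9}$$
Indeed, since $\operatorname{adj}A$ is symmetric, the $G$-derivative has norm at most $2J_{n-1}+nw/|G|$. For the $A$-derivative, write $w=|G|^{2-n}|\det A_\top|$, where $A_\top$ is the upper left block of size $n-1$. Up to sign, the derivatives with respect to the entries of $A_\top$ are $(n-2)$-minors of $B$.

For a unit vector $e$ and $\rho\ge0$, define
$$T=\max_{|v_i|=1}|Be\wedge Bv_1\wedge\dots\wedge Bv_{n-3}|,\qquad F=\rho J_{n-1}+J_{n-2}.$$
For $n=3$ this means $T=|Be|$.

Fix $a\in(0,1/4)$ such that, for each unit vector $v$, the set $\{e:|\langle e,v\rangle|<4a\}$ occupies at most a quarter of $S^{n-1}$. For a parameter $L\ge1$, consider the condition
$$|Ae|\ge a|A|\quad\text{and}\quad\rho|A|\ge L|G|.\tag{10}$$
Define
$$\kappa(G,A,\rho,e)=\begin{cases}T+F&\text{if (10) holds},\\ T&\text{otherwise},\end{cases}$$
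and put $\kappa=0$ when $G=0$. This is a Borel function, even in $e$.

### 2.2. A uniform bound for polynomials

We use the following standard facts about a fixed semialgebraic family [BCR].

- Its members have a uniformly bounded number of connected components.
- A point can be chosen in each nonempty member, semialgebraically in the parameters.
- One-variable functions in such a family are $C^1$ and monotone on each of boundedly many intervals, after boundedly many points are removed. Each graph lies in the zero set of a nonzero polynomial of uniformly bounded degree.

**Lemma 1.** There is $L=L(n)$ such that every polynomial $P$ on $\mathbb R^n$ of degree at most $n-1$ satisfies
$$\int_{\mathbb R^n}\kappa\big(\nabla P(y),D^2P(y),|y|,y/|y|\big)\,\frac{dy}{|y|^2}\le C.$$

*Proof.* Here $G=\nabla P$, $A=D^2P$, $\rho=|y|$ and $e=y/|y|$. All integrals are restricted to $\{G\ne0\}$.

For every affine $j$-plane $V$,
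$$\int_V|\Lambda^j(B|_V)|\,d\mathcal H^j\le C.\tag{11}$$
To see this, apply the area formula to each map formed by $j$ components of $\nu|_V$. Its image lies in $[-1,1]^j$. The points of a fibre with nonzero Jacobian are isolated in that fibre, so their number is uniformly bounded.

*Step 1: the term $T$.* Average (11) over linear subspaces $V$ of dimension $n-2$. Polar coordinates and rotation invariance give
$$\int_{\mathbb R^n}\mathbb E_W|Be\wedge(\Lambda^{n-3}B)\xi_W|\,\frac{dy}{|y|^2}\le C.$$
Here $W$ is a uniformly distributed $(n-3)$-dimensional subspace of $e^\perp$, and $\xi_W$ is its unit multivector. The expression $\mathbb E_W|S\xi_W|$ is a rotation-invariant norm on linear maps $S:\Lambda^{n-3}e^\perp\to\Lambda^{n-2}\mathbb R^n$. It is therefore comparable to the operator norm. Thus $\int T|y|^{-2}dy\le C$.

*Step 2: the term $F$ on one annulus.* The quantity $J_j$ is at most the sum of $|\Lambda^j(B|_V)|$ over the coordinate $j$-planes $V$. By (11) and Fubini's theorem, $\int_{|y|\le2r}J_j\le Cr^{n-j}$. Consequently
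$$\int_{r\le|y|\le2r}F\,|y|^{-2}\,dy\le C\qquad(r>0).$$

*Step 3: counting annuli.* Let $U$ be the set of $y\neq0$ where $G\ne0$ and (10) holds. It remains to show that $U$ meets boundedly many dyadic annuli. The set $\mathcal R=\{|y|:y\in U\}$ has boundedly many components, so it suffices to bound its logarithmic measure $\int_{\mathcal R}dr/r$.

For $r\in\mathcal R$, choose a point $r\theta(r)\in U$ with $|\theta(r)|=1$. Make this choice semialgebraically in $r$, $L$ and the coefficients of $P$. Put $g(r)=G(r\theta(r))$. The graph of each component $g_i$ satisfies a nontrivial polynomial equation of degree at most some $d=d(n)$. Since $L$ was a parameter of the family, $d$ does not depend on $L$. Now fix
$$L>2(d+1)/a.$$

The components of $\theta$ are bounded and have boundedly many intervals of monotonicity. Thus $\int_{\mathcal R}|\theta'|\,dr\le C$, and the set where $r|\theta'|>a/2$ has bounded logarithmic measure. At almost every other $r\in\mathcal R$, condition (10) gives
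$$r|g'|=r|A(\theta+r\theta')|\ge\tfrac a2\,r|A|\ge\tfrac{aL}2|g|>(d+1)|g|.$$
Hence $r|g_i'|>(d+1)|g_i|$ for some $i$.

Up to finitely many points, the set where this last inequality holds is a union of boundedly many intervals on which $g_i$ is $C^1$ and nonzero. On such an interval put $t=\log r$ and $\phi(t)=\log|g_i(r)|$, so that $|\phi'|>d+1$.

In the equation $\sum c_{jk}r^jg_i^k=0$, the largest term in absolute value is at most $(d+1)^2$ times the second largest. So for each $t$ there are distinct pairs $(j,k)$ and $(j',k')$, with nonzero coefficients, such that
$$\Big|(j-j')t+(k-k')\phi(t)+\log|c_{jk}/c_{j'k'}|\Big|\le2\log(d+1).$$
For fixed pairs, the expression inside the bars has a continuous derivative of modulus at least $1$. The inequality therefore holds on a set of $t$ of length at most $4\log(d+1)$. Summing over the pairs, the intervals and $i$ bounds the logarithmic measure of $\mathcal R$. ∎

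### 2.3. The cost of removing curvature

Fix $L$ as in Lemma 1.

**Lemma 2.** Suppose $w_0=w(G_0,A_0)>0$. There is a set $E$, occupying at least half of $S^{n-1}$, with the following property. Let $(G(\rho),A(\rho))$, $\rho\ge0$, be a $C^1$ path starting at $(G_0,A_0)$, with $A(\rho)$ symmetric and $G(\rho)=0$ for large $\rho$. Suppose that a continuous function $\mu$ satisfies
$$|A'|\le\mu,\qquad|G'|\le\rho\mu.$$
Then for every $e\in E$,
$$w_0\le C\int_0^\infty\mu(\rho)\,\kappa(G(\rho),A(\rho),\rho,e)\,d\rho.$$

*Proof.* Dividing $G$, $A$ and $\mu$ by $|G_0|$, we may assume $|G_0|=1$. Let $B_0$, $s$ and $J$ be the initial values of $B$, $s_{n-2}$ and $J_{n-2}$. Put $\alpha=|A_0|$. By (8), $w_0\le sJ\le\alpha J$, so these numbers are positive.

Let $v$ and $v'$ be unit right singular vectors of $A_0$ and $B_0$ for their largest singular values. Define
$$E=\{e:|\langle e,v\rangle|\ge4a,\ |\langle e,v'\rangle|\ge4a\}.$$
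For $e\in E$ we have
$$|A_0e|\ge4a\alpha,\qquad T|_{\rho=0}\ge4aJ.\tag{12}$$
For the second inequality, use the next $n-3$ right singular vectors of $B_0$ in the definition of $T$.

Let $\tau$ be the first value of $\rho$ at which one of the following holds:
$$w=w_0/2,\qquad |G-G_0|=1/2,\qquad |A-A_0|=a\alpha.$$
It is finite because $G$ eventually vanishes. On $[0,\tau]$ we have $w\ge w_0/2$, $\frac12\le|G|\le\frac32$ and $\frac\alpha2\le|A|\le2\alpha$. We claim that
$$w_0\le C\int_0^\tau\mu F\,d\rho.\tag{13}$$

- In the first case, use $|w'|\le C\mu F$, which follows from (9).
- In the second case, $\int_0^\tau\rho\mu\ge1/2$, and (8) gives $J_{n-1}\ge w_0/3$ on $[0,\tau]$.
- In the third case, $\int_0^\tau\mu\ge a\alpha$, and (8) gives $J_{n-2}\ge w_0/(4\alpha)$ on $[0,\tau]$.

This proves (13).

Put $R=4L/\alpha$. For $R\le\rho\le\tau$ we have $|Ae|\ge3a\alpha\ge a|A|$ and $\rho|A|\ge2L\ge L|G|$. Thus (10) holds, and $\kappa\ge F$ in this range.

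Now let $\tau_1=\min(R,\tau)$. On $[0,\tau_1]$, the definition of $B$ and (8) give
$$|B'|\le C(|A'|+\alpha|G'|)\le C_1\mu,\qquad F\le(1+16L)J_{n-2}.\tag{14}$$
If $|B-B_0|\le\varepsilon s$ with $\varepsilon\le1$, expanding minors gives
$$|\Lambda^{n-2}B-\Lambda^{n-2}B_0|\le C\sum_{j=0}^{n-3}|\Lambda^jB_0|\,(\varepsilon s)^{n-2-j}\le C_2\varepsilon J.$$
Fix $\varepsilon=\varepsilon(n)\in(0,1]$ with $C_2\varepsilon\le2a$. By (12) and (14), whenever $\rho\le\tau_1$ and $C_1\int_0^\rho\mu\le\varepsilon s$, we have
$$T\ge2aJ,\qquad J_{n-2}\le2J.\tag{15}$$

If $C_1\int_0^{\tau_1}\mu\le\varepsilon s$, then (14) and (15) give $F\le CT\le C\kappa$ on $[0,\tau_1]$. Hence $F\le C\kappa$ on all of $[0,\tau]$, and (13) proves the lemma.

Otherwise, choose $\tau_2<\tau_1$ with $C_1\int_0^{\tau_2}\mu=\varepsilon s$. Then (15) gives
$$\int_0^{\tau_2}\mu\kappa\,d\rho\ge\frac{2a\varepsilon}{C_1}sJ\ge\frac{2a\varepsilon}{C_1}w_0 .\qquad∎$$

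### 2.4. Conclusion of the proof

Let $P_x$ be the Taylor polynomial of $f$ of degree $n-1$ centred at $x$. Fix $z$ and a unit vector $e$, and put $x=z+\rho e$. The derivative of the Taylor sum telescopes:
$$\frac{d}{d\rho}P_x(y)=\frac1{(n-1)!}D^nf(x)[e,y-x,\dots,y-x].$$
Set $G(\rho)=\nabla P_x(z)$ and $A(\rho)=D^2P_x(z)$. Since $n\ge3$, this path starts at $(\nabla f(z),D^2f(z))$. It vanishes for large $\rho$ because $f$ has compact support. Differentiating the last display in $y$ shows that Lemma 2 applies with
$$\mu(\rho)=\rho^{n-3}|D^nf(z+\rho e)|.$$

Integrate the conclusion of Lemma 2 over $e\in E$, and use $dx=\rho^{n-1}d\rho\,de$. We obtain, for every $z$,
$$w(\nabla f(z),D^2f(z))\le C\int|D^nf(x)|\;\kappa\Big(\nabla P_x(z),D^2P_x(z),|z-x|,\frac{z-x}{|z-x|}\Big)\frac{dx}{|z-x|^2}.$$
Integrate in $z$ and exchange the order of integration. For fixed $x$, Lemma 1 applied to the polynomial $y\mapsto P_x(x+y)$ bounds the $z$-integral by a constant. This proves (7). ∎

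## 3. Proof of Theorem B

Let $Q_0=[0,1]^n$. For $g\in C^\infty(Q_0)$, put
$$b^*(g,c)=\sum_\sigma b(\{g=c\}\cap\sigma),$$
where $\sigma$ runs over all closed faces of $Q_0$, including $Q_0$ itself. Call $c$ *regular* if it is a regular value of every $g|_\sigma$; in particular, it is not the value at a vertex. Almost every $c$ is regular.

**Lemma 3.** $\displaystyle\int b^*(g,c)\,dc\le C_n\|g\|_{W^{n,1}(Q_0)}$.

*Proof.* For regular $c$, each $\{g=c\}\cap\sigma$ is a compact manifold with corners. Almost every linear height function is a stratified Morse function on it. Its total Betti number is at most the number of critical points on all its strata [GM].

Average over the direction of the height function. By the area formula for the Gauss map, a face $\sigma$ of dimension $j\ge2$ contributes a constant times the total absolute curvature of the hypersurface $\{g=c\}\cap\sigma$ in $\sigma$. An edge contributes its number of points with $g=c$.

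Extend $g|_\sigma$ to a function in $C^j_c(\mathbb R^j)$ with comparable $W^{j,1}$ norm, by higher-order reflections and a cutoff. By Theorem A, the contribution of $\sigma$, integrated in $c$, is at most $C\|g\|_{W^{j,1}(\sigma)}$. For an edge it equals $\int_\sigma|g'|$. Finally, applying the fundamental theorem of calculus in each of the $n-j$ normal directions gives
$$\|g\|_{W^{j,1}(\sigma)}\le C\|g\|_{W^{n,1}(Q_0)}.\qquad∎$$

**Localisation.** Fix a smooth triangulation of $M$. In barycentric coordinates, divide each simplex into the pieces $\{t_i\ge t_j\text{ for all }j\}$. The ratios $t_j/t_i$ identify each piece with $Q_0$, compatibly along faces. Subdivide these cubes into cubes $Q$ of side $h=1/N$, where $N\geq1$ is an integer. Let $f_Q$ be $f|_Q$ rescaled to a function on $Q_0$. For almost every $c$,
$$b(\Sigma_c)\le\sum_Qb^*(f_Q,c).\tag{16}$$
Indeed, filtering by skeleta bounds $b(\Sigma_c)$ by the sum of $\dim H_*(\Sigma_c\cap\sigma,\Sigma_c\cap\partial\sigma)$ over all cells $\sigma$. Each $\Sigma_c\cap\sigma$ is a compact orientable manifold with boundary $\Sigma_c\cap\partial\sigma$. By Lefschetz duality, the corresponding summand equals $b(\Sigma_c\cap\sigma)$.

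**Proof of (5).** Assume $f\not\equiv0$, and put $a_Q=\|f_Q\|_{W^{n,1}(Q_0)}$. The embedding $W^{n,1}(Q_0)\subset C^0(Q_0)$ gives $\max|f_Q|\le Ca_Q$. By (16) and Lemma 3,
$$\int|c|^{p-1}b(\Sigma_c)\,dc+\max|f|^p\le C\sum_Qa_Q^p.$$
Hölder's inequality, rescaling and interpolation of intermediate derivatives give
$$\sum_Qa_Q^p\le Ch^{-n}\sum_{j=0}^nh^{jp}\|f\|_{W^{j,p}}^p\le Ch^{-n}\big(\|f\|_p+h^n\|f\|_{W^{n,p}}\big)^p.$$
Choose $h^n$ comparable to $\|f\|_p/\|f\|_{W^{n,p}}\le1$. The right side becomes at most $C\|f\|_p^{p-1}\|f\|_{W^{n,p}}$.

If $f$ has no zeros, then $\sum m_\Omega^p=\max|f|^p$. Otherwise each nodal domain $\Omega$ contains a component of $\Sigma_t$ or $\Sigma_{-t}$ for every $0<t<m_\Omega$. Hence $\sum m_\Omega^p\le p\int|c|^{p-1}b(\Sigma_c)\,dc$. This proves (5), and $p=1$ gives (4).

**Barcodes.** For almost every $c\in(\min f,\max f)$, the number of bars containing $c$ is $b(\{f\le c\})$. The Mayer–Vietoris sequence and $\Sigma_c\ne\emptyset$ give
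$$b(\{f\le c\})\le b(M)+b(\Sigma_c)\le(1+b(M))\,b(\Sigma_c).\tag{17}$$
Thus $\ell(f)\le C\|f\|_{W^{n,1}}$ for smooth $f$. A general $f\in W^{n,1}$ is a limit of smooth functions in that norm, hence uniformly. By the stability theorem [CSGO], the sum of the $j$ longest finite bar lengths is continuous under uniform convergence. Passing to the limit and then letting $j\to\infty$ completes the proof. ∎

## 4. Proof of Theorem C

Throughout this section $n\ge3$. The first lemma follows Yomdin's method [Y2]; we include the version needed for cubes.

**Lemma 4.** If $\|g\|_{C^k(Q_0)}\le1$ and $1\le r<k/n-1$, then $\int b^*(g,c)^r\,dc\le C(n,k,r)$.

*Proof.* Let $0<\delta<1$. By the quantitative Sard theorem [Y1], the non-regular values of $g$ can be covered by $C\delta^{-n/k}$ intervals of length $\delta$. So, outside a set of $c$ of measure $C\delta^{1-n/k}$, the whole interval $[c-\delta,c+\delta]$ is regular.

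By Jackson's theorem there is a polynomial $P$ of degree at most $C\delta^{-1/k}$ with $|P-g|\le\delta/2$ on $Q_0$. Within each face,
$$\{g=c\}\subset\{|P-c|\le\delta/2\}\subset\{|g-c|\le\delta\}.$$
For $c$ as above, the composite inclusion is a homotopy equivalence. The total Betti number of the first set is therefore at most that of the second. By Milnor's bound [Mi], the latter is at most $C(1+\deg P)^n\le C\delta^{-n/k}$.

It follows that $|\{c:b^*(g,c)>t\}|\le Ct^{1-k/n}$ for large $t$. Since $b^*(g,c)=0$ for $|c|>1$, the lemma follows. ∎

Write $\mathbb B_r$ for the ball of radius $r$ centred at $0$.

**Lemma 5.** Let $H$ be $\mathbb R^n$ or a closed half-space containing $0$. Let $g$ be smooth on $\mathbb B_3$, with $|g|,|\nabla g|,|D^2g|\le1$ and $g=0$ on $\partial H\cap\mathbb B_3$. Write $g(\overline{\mathbb B}_1\cap H)=[c_-,c_+]$. For almost every $c$ in this interval,
$$l(c):=\int_{\{g=c\}\cap\mathbb B_3\cap H}\frac{d\mathcal H^{n-1}}{|\nabla g|}\ge C_n^{-1}\operatorname{dist}(c,\{c_-,0,c_+\})^{n/2-1}.$$

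*Proof.* Let $c$ be a regular value for which the distance $\delta$ on the right is positive. Note that $\delta\le1$. We first show that both $\{g<c\}$ and $\{g>c\}$ have volume at least $\delta^{n/2}/C$ in $\mathbb B_2\cap H$.

Take $x_0\in\overline{\mathbb B}_1\cap H$ with $g(x_0)=c_-$. Taylor's formula gives $g<c$ on the half-ball
$$|x-x_0|<\sqrt\delta/2,\qquad\langle\nabla g(x_0),x-x_0\rangle\le0.$$
If this half-ball lies in $H$, the volume bound follows. Otherwise it meets $\partial H\cap\mathbb B_{3/2}$, so $c>0$ and hence $c\ge\delta$. Then $g<c$ on the open $\delta$-neighbourhood of $\partial H\cap\mathbb B_2$. Its volume in $\mathbb B_2\cap H$ is at least $\delta/C\ge\delta^{n/2}/C$. Apply the same argument to $-g$ for the other set.

The relative isoperimetric inequality, whose constant is uniform over the convex sets $\mathbb B_2\cap H$, now gives
$$\mathcal H^{n-1}(\{g=c\}\cap\mathbb B_2\cap H)\ge\delta^{(n-1)/2}/C.$$
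If $|\nabla g|\le\sqrt\delta$ on this set, we are done.

Otherwise the set contains a point $x$ with $s=|\nabla g(x)|>\sqrt\delta$. In the ball of radius $s/2$ about $x$, the gradient differs from $\nabla g(x)$ by at most $s/2$. By Taylor's formula, the level set in this ball contains a graph through $x$ over the tangent disc of radius $s/4$. The graph is connected and avoids $\partial H$, since $c\ne0$, so it lies in $H$. It contributes at least $s^{n-2}/C\ge\delta^{n/2-1}/C$ to $l(c)$. ∎

### Sufficiency of $q>n/2$

Let $q'=q/(q-1)$. The assumption means that $\gamma=(n/2-1)/(q-1)<1$. Choose $t>1$ with $t\gamma<1$, let $t'$ be its conjugate exponent, and fix an integer $k$ with $q't'<k/n-1$.

Let $f\in E_\lambda$ with $\|f\|_2=1$. Elliptic regularity gives $\|f\|_{W^{j,2}}\le C_j(1+\lambda)^{j/2}$. If $M$ has boundary, extend $f$ smoothly across it, preserving these estimates.

Use the cubes of Section 3, with $h$ comparable to a small fixed multiple of $(1+\lambda)^{-1/2}$. Fix a finite atlas that flattens the boundary. Each cube $Q$ lies in a coordinate ball of radius $C_0h$ centred in $Q$. Let $V_Q$ be the concentric ball of radius $3C_0h$. The balls $V_Q$ have bounded overlap. Put
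$$d_Q=C_1\sum_{j\le k}h^j\sup_{V_Q}|D^jf|.$$
The rescaled Sobolev embedding gives
$$\sum_Qd_Q^2\le Ch^{-n}\sum_{j\le k+n}h^{2j}\|f\|_{W^{j,2}}^2\le Ch^{-n}.$$
Since $q'\le2$ and there are $O(h^{-n})$ cubes, it follows that
$$\sum_Qd_Q^{q'}\le Ch^{-n}.\tag{18}$$

Cubes with $d_Q=0$ contribute nothing. For the others, a large fixed $C_1$ ensures that Lemma 4 applies to $f_Q/d_Q$, and that Lemma 5 applies to $f/d_Q$ on $V_Q$ rescaled to $\mathbb B_3$. The function $b^*(c)=b^*(f_Q/d_Q,c)$ vanishes outside $[c_-,c_+]$. The two lemmas give
$$\int_{c_-}^{c_+}(b^*)^{q'}\,l^{-1/(q-1)}\,dc\le C\Big(\int(b^*)^{q't'}\Big)^{1/t'}\Big(\int_{c_-}^{c_+}\operatorname{dist}(c,\{c_-,0,c_+\})^{-t\gamma}dc\Big)^{1/t}\le C.$$
By Hölder's inequality and the coarea formula,
$$\begin{aligned}\int u(c)\,b^*(f_Q,c)\,dc&=d_Q\int u(d_Qc)\,b^*(c)\,dc\\&\le Cd_Q\Big(\int u(d_Qc)^q\,l(c)\,dc\Big)^{1/q}\le Cd_Q\,h^{-n/q}\|u\circ f\|_{L^q(V_Q\cap M)}.\end{aligned}$$
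Sum over $Q$, using (16), Hölder's inequality, (18) and bounded overlap:
$$\int u(c)\,b(\Sigma_c)\,dc\le Ch^{-n}\|u\circ f\|_q\le C(1+\lambda)^{n/2}\|u\circ f\|_q.$$
By (17), $\Phi_u(f)\le(2+b(M))\int u(c)\,b(\Sigma_c)\,dc$. This proves (3).

### Necessity of $q>n/2$

Take a smooth function, supported in the interior of $M$, whose global minimum is negative and is attained at a single nondegenerate point. It lies in the domain of every power of the Laplacian, so its eigenfunction expansion converges in $C^2$. A suitable normalised partial sum $f\in E_\lambda$ therefore also has a unique, negative, nondegenerate interior global minimum. In particular,
$$\operatorname{vol}\{f\le\min f+t\}\le Ct^{n/2}.$$

Fix a small $t_0>0$. Let $u_j(\min f+t)=1/(t\log(1/t))$ for $1/j\le t\le t_0$, and extend $u_j$ continuously by constants. Then
$$\Phi_{u_j}(f)\ge\int_{1/j}^{t_0}\frac{dt}{t\log(1/t)}\longrightarrow\infty .$$
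On the other hand, a dyadic decomposition in $t$ gives, uniformly in $j$,
$$\int_M(u_j\circ f)^{n/2}\le C+C\sum_{i\ge1}(2^i/i)^{n/2}\,2^{-in/2}<\infty,$$
because $n>2$. Thus (3) fails for this single $f$ whenever $q\le n/2$. ∎

## 5. Sharpness of Theorem B

**The number of derivatives.** This is the standard bump example; compare Buhovsky's example in [PPS]. Let $0<s<n$. Place $N^n$ disjoint bumps of width comparable to $1/N$ and height $N^{-s}$ in a chart. Their sum is bounded in $C^s$, whereas $\int b_0(\Sigma_c)\,dc\ge N^{n-s}$. So (4) fails even with the $C^s$ norm on the right.

**The exponent in the weighted inequality.**

**Proposition 6.** If $n\ge3$ and $1<p\le\infty$, then (6) fails on every $M$.

*Proof.* In an interior chart, choose a compactly supported smooth function $f_0\ge0$ equal to $x_1^2$ on $[-1,1]^n$. Let $\psi\in C_c^\infty(\mathbb B_1)$ satisfy $0\le\psi\le1=\psi(0)$. For small $r$, choose about $r^{1-n}$ disjoint closed balls of radius $r$ in this cube, with centres $y_j$ on $\{x_1=0\}$. Put
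$$\delta=r^{n-1/p},\qquad f(x)=f_0(x)-\delta\sum_j\psi\big((x-y_j)/r\big).$$
The balls have total volume $O(r)$, so $\|f\|_{W^{n,p}}\le C(1+\delta r^{-n}r^{1/p})\le C$.

Take a continuous $u$ supported in $(-\delta,0)$, with $0\le u\le1$ and $\int u\ge\delta/2$. For $-\delta<c<0$, each ball contains a component of $\Sigma_c$. Hence
$$\int u(c)\,b_0(\Sigma_c)\,dc\ge C^{-1}\delta r^{1-n}=C^{-1}r^{1/p'}.$$
But $f<0$ only where $|x_1|<\sqrt\delta$, so $\|u\circ f\|_{p'}\le C\delta^{1/(2p')}$. Inequality (6) would force $r^2\le C\delta$. This fails as $r\to0$, since $n-1/p>2$. ∎
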